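\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\renewcommand{\S}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title[The Cheeger constant of conformally round three-spheres]{A sharp upper bound for the Cheeger constant of conformally round three-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C42, 58J50; Secondary 49Q05, 53C18.}
\keywords{Cheeger constant, conformal class, Jacobi operator, min-max theory, minimal surfaces, Yamabe flow.}

\begin{document}

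\begin{abstract}
We prove that, among the metrics of given volume in the conformal class of the round three-sphere, the round metrics are the only ones with the largest Cheeger constant. This is the analogue, for the $1$-Laplacian in dimension three, of the eigenvalue inequality of Hersch and of El Soufi and Ilias. For the proof, we introduce a min-max width which dominates half the product of the Cheeger constant and the volume. We show that it is generically the area of a connected minimal surface of index at most one, or the sum of the areas of two connected stable ones, and we obtain its sharp conformal upper bound without any curvature assumption.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in spectral geometry is to find the metrics of given volume for which a Poincar\'e inequality holds with the best constant. For the $L^2$ inequality on spheres the answer is classical. Hersch \cite{Hersch} proved that the round metric maximizes the first nonzero eigenvalue of the Laplacian among the metrics of the same area on $\S^2$. Using the conformal volume of Li and Yau \cite{LiYau}, El Soufi and Ilias \cite{EI86} obtained the same conclusion in the conformal class of the round metric $g_0$ of $\S^n$.

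For the $L^1$ inequality, the eigenvalue is replaced by the Cheeger constant
\[
h(g)=\inf_E\frac{P_g(E)}{\min\{\Vol_g(E),\Vol_g(E^c)\}}
=\inf_f\frac{\int|\nabla f|\,dv_g}{\min_{c\in\mathbb R}\int|f-c|\,dv_g},
\]
where $P_g(E)$ is the perimeter of the set $E$. Here Hersch's argument does not give the right constant, since one cannot in general arrange, by a conformal transformation, that all equators bisect the volume. Matei \cite{Matei} obtained conformal upper bounds for the first eigenvalue of the $p$-Laplacian, $1<p\le n$, but her constant is that of the round sphere only for $p=2$. Related bounds, with constants that are not sharp, are due to Papasoglu \cite{Papasoglu}, to Glynn-Adey and Liokumovich \cite{GL}, and to Colbois and Provenzano \cite{CP}.

The closest sharp result that we know is due to Ambrozio and Montezuma \cite{AM}. By means of the Yamabe flow, they showed that the Simon--Smith width of a metric $g\in[g_0]$ on $\S^3$ with \emph{positive Ricci curvature} is at most $(16/\pi)^{1/3}\Vol(g)^{2/3}$. Since every sweepout contains a surface that bisects the volume, this gives the sharp bound for $h(g)$ among such metrics.

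Our first theorem solves the problem in the whole conformal class.

\begin{maintheorem}\label{theorem1}
Let $g$ be a smooth metric on $\S^3$ conformal to the round metric. Then
\[
h(g)\,\Vol(g)^{1/3}\le\Big(\frac{128}{\pi}\Big)^{1/3}.
\]
Furthermore, equality holds if and only if $g$ has constant sectional curvature.
\end{maintheorem}

The proof gives more: the volume in the definition of $h(g)$ may be replaced by any absolutely continuous measure with the same total mass (see Theorem \ref{theoremW}).

Without a curvature assumption, a min-max minimal surface may have any number of stable components, and each of them contributes to the rate at which the width decreases along the flow. We avoid this difficulty by changing the width. Let $K_g(a)$ be the space of all sets $E\subset\S^3$ with $P_g(E)\le a$, with the $L^1$ topology, and let $\sd$ denote the symmetric difference. A \emph{character of order $a$} is a continuous map $\tau:K_g(a)\to\Z_2$ such that $\tau(\S^3)=1$ and
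\begin{equation}\label{additive}
\tau(E\sd F)=\tau(E)+\tau(F)\quad\text{whenever}\quad P_g(E)+P_g(F)\le a.
\end{equation}
One may think of $\tau$ as a consistent choice of the large side of each surface of area at most $a$. We define the \emph{additive width} of $g$ by
\[
\Theta(g)=\sup\{a\ge0:\text{there is a character of order $a$}\}.
\]
Without \eqref{additive}, this would be the mountain-pass level of the perimeter between $\emptyset$ and $\S^3$. The effect of \eqref{additive} is described by our second theorem. Recall that a metric is \emph{bumpy} if no closed embedded minimal surface has a nontrivial Jacobi field.

\begin{maintheorem}\label{theorem2}
Every metric $g$ on $\S^3$ satisfies $\Theta(g)\ge\frac12h(g)\Vol(g)$. If $g$ is bumpy, then one of the following holds:
\begin{enumerate}
\item $\Theta(g)$ is the area of a connected closed embedded minimal surface of index at most one;
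\item $\Theta(g)$ is the sum of the areas of two connected closed embedded stable minimal surfaces.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Characters are modelled on the tangles of Robertson and Seymour \cite{RS} in graph theory. Decompositions of three-manifolds by surfaces of controlled area were used by Lackenby \cite{Lackenby} to bound Cheeger constants, and by Liokumovich and Maximo \cite{LM} to bound the areas of connected fibers. The strategy of differentiating a width along a geometric flow is that of \cite{CM,MN12,AM}. We do not claim the sharp conformal bound for the Simon--Smith or Almgren--Pitts widths, and our method is specific to dimension three.
\end{remark}

{\bf Outline of the paper.}
Section \ref{pre} collects the results of min-max theory that we need, together with an estimate for the integral of the scalar curvature over minimal surfaces of index at most one. Section \ref{width} is devoted to the additive width and contains the proof of Theorem \ref{theorem2}. In Section \ref{round}, we follow this width along the Yamabe flow and deduce Theorem \ref{theorem1}. The examples of Section \ref{exa} show that the conformal hypothesis cannot be dropped, and that $\Theta$ differs from the usual width.

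\section{Preliminaries}\label{pre}

\subsection{Sets of finite perimeter and min-max theory}

Subsets of $\S^3$ are assumed to have finite perimeter, and are identified when they differ by a null set. They carry the $L^1$ topology, given by the distance $\Vol(E\sd F)$. We write $P(E;U)$ for the perimeter of $E$ in $U$, and we omit the metric from the notation when it is fixed. The perimeter is lower semicontinuous, the spaces $K(a)$ are compact, the operation $\sd$ is continuous, and
\[
P(E^c)=P(E),\qquad P(E\sd F)\le P(E)+P(F).
\]

By a \emph{minimal surface} we mean a closed embedded one, possibly disconnected. It is two-sided and bounds exactly two sets, which are complementary. We denote by $|\Sigma|$ its area and by
\[
J=-\Delta-(|\sigma|^2+\Ric(N,N))
\]
its Jacobi operator, where $\sigma$ is the second fundamental form and $N$ is a unit normal. The index of $\Sigma$ is the number of negative eigenvalues of $J$.

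Let $\Gamma$ be the space of $C^5$ metrics on $\S^3$. Smooth bumpy metrics are dense in $\Gamma$, even if one asks that immersed minimal surfaces be nondegenerate as well \cite{White91,White17}. The following consequence of Sharp's compactness theorem is standard.

\begin{lemma}\label{finite}
Let $g\in\Gamma$ be bumpy and let $\Lambda>0$. There are only finitely many minimal surfaces $\Sigma^1,\dots,\Sigma^m$ of index at most one and area at most $\Lambda$. For $g'$ in a neighborhood $\mathcal U\subset\Gamma$ of $g$, there is a unique $g'$-minimal surface $\Sigma^i(g')$ near $\Sigma^i$. It has the same index as $\Sigma^i$ and depends on $g'$ in a $C^1$ way. Every $g'$-minimal surface of index at most one and area at most $\Lambda$ is one of the $\Sigma^i(g')$.
\end{lemma}

\begin{proof}
Consider a sequence of such surfaces, for metrics converging to $g$. The number of their components is bounded, by the monotonicity formula. By \cite{Sharp}, a subsequence converges to a $g$-minimal surface with multiplicities. A multiplicity larger than one would produce a Jacobi field on the limit, so the convergence is graphical with multiplicity one. The lemma now follows from the implicit function theorem \cite[Theorem 2.1]{White91}.
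\end{proof}

A path of sets is \emph{$\mathbf F$-continuous} if it is continuous in $L^1$ and its boundaries vary continuously as varifolds. The perimeter is continuous along such a path. We shall use the following interpolation result.

\begin{lemma}[Almgren, Pitts]\label{interpolation}
Let $g$ be smooth. Given $\Lambda,\varepsilon>0$, there is $\eta>0$ such that any $E,F\in K(\Lambda)$ with $\Vol(E\sd F)<\eta$ are joined by an $\mathbf F$-continuous path on which the perimeter is at most $\max\{P(E),P(F)\}+\varepsilon$.
\end{lemma}

The discrete form of this statement is \cite[Lemma 3.8]{Pitts}; see \cite[Lemma A.1]{ZZ} for sets of finite perimeter. One passes to continuous paths by \cite[Theorem 14.1]{MN14}; see \cite[Section 1.3]{Zhou}. The uniformity of $\eta$ comes from the compactness of $K(\Lambda)$.

Let $\ell_g(E,F)$ be the infimum, over all $\mathbf F$-continuous paths from $E$ to $F$, of the maximum of $P_g$ along the path. It depends continuously on $g$. For smooth $g$,
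\begin{equation}\label{component}
\ell_g(E,F)\le a\iff E\text{ and }F\text{ lie in the same component of }K_g(a).
\end{equation}
Indeed, a Hausdorff limit of the images of almost optimal paths is a connected subset of $K_g(\ell_g(E,F))$. Conversely, two points of a component are joined by arbitrarily fine chains in it, and Lemma \ref{interpolation} applies to each step.

\begin{theorem}[Zhou, {\cite[Theorem 4.1]{Zhou}}]\label{minmax}
Let $g$, $\Lambda$ and $\mathcal U$ be as in Lemma \ref{finite}, and let $g'\in\mathcal U$ be smooth. If
\[
\max\{P_{g'}(E),P_{g'}(F)\}<\ell_{g'}(E,F)<\Lambda,
\]
then $\ell_{g'}(E,F)=|\Sigma^i(g')|_{g'}$ for some $i$.
\end{theorem}

Zhou proves that, when all immersed minimal surfaces are nondegenerate, the width of a $k$-parameter relative homotopy class of sets is the area of a minimal surface of multiplicity one and index at most $k$, provided that it exceeds the perimeters at the boundary. We take $k=1$. Any two paths $\Phi,\Psi$ from $E$ to $F$ are homotopic in $L^1$ with fixed endpoints, through $(\Phi\cap B_s)\cup(\Psi\setminus B_s)$, where the round balls $B_s$ grow from $\emptyset$ to $\S^3$. In \cite{Zhou} the endpoints are fixed only asymptotically, which does not change the width, by Lemma \ref{interpolation}. Thus his width is $\ell_{g'}(E,F)$. The statement for all smooth $g'\in\mathcal U$ follows by approximation and Lemma \ref{finite}.

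\subsection{Scalar curvature along minimal surfaces of low index}

The next estimate uses two families of test functions for the second eigenvalue of $J$. Meromorphic functions are the classical choice; see \cite[Appendix A]{MN12}. They do not give the constant we need in odd genus. There we also use conformal transformations of the ambient sphere, as El Soufi and Ilias did in \cite{EI00}. These were combined with the Gauss--Bonnet theorem to treat surfaces of positive genus in \cite{Souam,BCMN}. We denote the scalar curvature by $R$.

\begin{proposition}\label{scalar}
Let $\Sigma$ be a connected minimal surface for a metric $\tilde g\in\Gamma$.
\begin{itemize}
\item[(i)] If $\Sigma$ is stable, then $\int_\Sigma R\le8\pi$. If $\Sigma$ has index one, then $\int_\Sigma R\le32\pi$.
\item[(ii)] Given $g\in[g_0]$ and $\Lambda>0$, there is a neighborhood of $g$ in $\Gamma$ such that, if $\tilde g$ lies in it and $\Sigma$ has index one and area at most $\Lambda$, then $\int_\Sigma R\le24\pi$.
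\end{itemize}
\end{proposition}

\begin{proof}
Let $\gamma$ be the genus of $\Sigma$ and put $q=|\sigma|^2+\Ric(N,N)$. By the Gauss equation and the Gauss--Bonnet theorem,
\begin{equation}\label{gauss}
\int_\Sigma q=\frac12\int_\Sigma(R+|\sigma|^2)+4\pi(\gamma-1).
\end{equation}
If $\Sigma$ is stable, then $\int_\Sigma q\le0$, and so $\int_\Sigma R\le8\pi$.

Suppose that $\Sigma$ has index one, and let $\varphi>0$ be a first eigenfunction of $J$. Let $\psi:\Sigma\to\S^n$ be a $C^1$ map with finite fibers. By \cite{Hersch,LiYau}, there is a conformal diffeomorphism $\Phi$ of $\S^n$ with $\int_\Sigma\varphi\,(\Phi\circ\psi)=0$. The second eigenvalue of $J$ is nonnegative. Testing it with the coordinates of $\Phi\circ\psi$ and summing, we get
\begin{equation}\label{hersch}
\int_\Sigma q\le\int_\Sigma|\nabla(\Phi\circ\psi)|^2.
\end{equation}
First let $\psi:\Sigma\to\S^2$ be a nonconstant holomorphic map of degree $d\le\lfloor(\gamma+3)/2\rfloor$. The right-hand side of \eqref{hersch} is $8\pi d$, and \eqref{gauss} gives
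\begin{equation}\label{parity}
\int_\Sigma(R+|\sigma|^2)\le
\begin{cases}24\pi&\text{if $\gamma$ is even,}\\ 32\pi&\text{if $\gamma$ is odd.}\end{cases}
\end{equation}
This proves (i), and also (ii) when $\gamma$ is even.

Now let $\gamma$ be odd, and let $\psi$ be the inclusion of $\Sigma$ in $(\S^3,g_0)$. The map $\Phi\circ\psi$ is conformal for the metric induced by $g$, so its energy for that metric is twice the round area of $\Phi(\Sigma)$. Let $H$ be the normalized mean curvature of $\Phi(\Sigma)$ in the round sphere. The Gauss equation and the conformal invariance of $\int|\mathring\sigma|^2$, where $\mathring\sigma$ is the trace-free part of $\sigma$, give
\[
2|\Phi(\Sigma)|_{g_0}\le2\int_{\Phi(\Sigma)}(1+H^2)\,dA_{g_0}
=\int_\Sigma|\mathring\sigma_g|_g^2\,dA_g+8\pi(1-\gamma)\le\int_\Sigma|\sigma_g|^2_g\,dA_g.
\]
Given $\delta>0$, if $\tilde g$ is close enough to $g$ in $C^1$, then the two metrics agree up to a factor $1+\delta$, and $|\sigma_g|_g\le(1+\delta)|\sigma|+\delta$ on every surface. Since $|\Sigma|\le\Lambda$, we can therefore choose the neighborhood so that, in the metric $\tilde g$,
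\[
\int_\Sigma|\nabla(\Phi\circ\psi)|^2\le\frac32\int_\Sigma|\sigma|^2+1.
\]
By \eqref{gauss} and \eqref{hersch}, $\int_\Sigma R\le2\int_\Sigma|\sigma|^2+2$. Adding twice \eqref{parity}, we obtain $3\int_\Sigma R\le64\pi+2<72\pi$.
\end{proof}

\section{Min-max characterization of the additive width}\label{width}

In this section, we prove Theorem \ref{theorem2}. The idea is that \eqref{additive} prescribes the value of a character near a disconnected minimal surface, so such a surface cannot prevent the character from being extended to a higher order.

\subsection{First properties}

Every character satisfies $\tau(\emptyset)=0$ and $\tau(E^c)=\tau(E)+1$, and restricts to a character of any lower order. There is no character of order $a$ if $\emptyset$ and $\S^3$ are joined by a path in $K(a)$, so $\Theta(g)$ is finite. If $g\le cg'$, then $P_g\le cP_{g'}$, and a character of order $a$ for $g$ restricts to one of order $a/c$ for $g'$. Hence
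\begin{equation}\label{lipschitz}
g\le cg'\quad\Longrightarrow\quad\Theta(g)\le c\,\Theta(g').
\end{equation}
In particular, $\Theta$ is a locally Lipschitz function on $\Gamma$, and $\Theta(cg)=c\,\Theta(g)$.

For an absolutely continuous probability measure $\mu$ on $\S^3$, put
\[
h(g,\mu)=\inf_{0<\mu(E)<1}\frac{P_g(E)}{\min\{\mu(E),\mu(E^c)\}}.
\]
When $\mu$ is the normalized volume of $g$, this is $h(g)\Vol(g)$.

\begin{lemma}\label{cheeger}
We have $\Theta(g)\ge\frac12h(g,\mu)$. In particular, $\Theta(g)>0$.
\end{lemma}

\begin{proof}
Write $h=h(g,\mu)$ and let $0\le a<h/2$. Every $E\in K(a)$ satisfies
\[
\min\{\mu(E),\mu(E^c)\}\le P(E)/h<1/2.
\]
Set $\tau(E)=0$ if $\mu(E)<1/2$, and $\tau(E)=1$ if $\mu(E)>1/2$. This map is continuous, $\tau(\S^3)=1$, and $\tau(E^c)=\tau(E)+1$. To check \eqref{additive} we may thus pass to complements and assume that $\tau(E)=\tau(F)=0$. Then
\[
\mu(E\sd F)\le\mu(E)+\mu(F)\le\frac{P(E)+P(F)}{h}<\frac12.\qedhere
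\]
\end{proof}

\subsection{Sublevel sets of the perimeter}

In this subsection and the next, $g$ is a fixed smooth bumpy metric and $L=\Theta(g)$. A set $S$ is a \emph{local minimizer} if $P(S)\le P(F)$ for all $F$ in an $L^1$ neighborhood of $S$. By the regularity theory of perimeter minimizers, $\partial S$ is then a stable minimal surface, or is empty. By Lemma \ref{finite}, each $K(a)$ contains only finitely many local minimizers.

\begin{lemma}\label{sublevel}
A local minimizer $S$ is an isolated point of $K(P(S))$. Every component of $K(a)$ contains a local minimizer. In particular, $K(a)$ has finitely many components.
\end{lemma}

\begin{proof}
A set in $K(P(S))$ close to $S$ has the same perimeter as $S$, and so is itself a local minimizer. The first assertion follows by finiteness.

Let $\mathcal C$ be a component of $K(a)$, and let $S$ minimize $P$ on the compact set $\mathcal C$. If $P(S)<a$, then by Lemma \ref{interpolation} every set close to $S$ with smaller perimeter would lie in $\mathcal C$, so $S$ is a local minimizer. Suppose that $P(S)=a$ and that $S$ is not a local minimizer. Choose $F_k\to S$ with $P(F_k)<a$. By the first case, the component of each $F_k$ in $K(a)$ contains a local minimizer. Hence infinitely many $F_k$ lie in a single component. This component is closed, so it is $\mathcal C$, which contradicts the choice of $S$.
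\end{proof}

It follows that there are only finitely many characters of each order. A diagonal argument then gives a map
\[
\tau:\{E:P(E)<L\}\to\Z_2
\]
whose restriction to $K(a)$ is a character for every $a<L$. We fix such a map.

Let $E$ be a set with smooth boundary, each component of which has area less than $L$. Write $E=E_0\sd E_1\sd\cdots\sd E_k$, where $E_0\in\{\emptyset,\S^3\}$ and $\partial E_1,\dots,\partial E_k$ are the components of $\partial E$, and define
\[
\bar\tau(E)=\tau(E_0)+\tau(E_1)+\dots+\tau(E_k).
\]
Two such decompositions differ by an even number of complements, so $\bar\tau(E)$ is well defined. By \eqref{additive}, $\bar\tau(E)=\tau(E)$ if $P(E)<L$.

\subsection{Characters near a disconnected minimal surface}

In the next lemma the perimeters $P(F_k)$ may tend to $L$, so the conclusion does not follow from the continuity of $\tau$ on the spaces $K(a)$. The retraction in the first step is a variant of one used by Marques and Neves in \cite{MN16}.

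\begin{lemma}\label{splitting}
Let $\Sigma$ be a minimal surface of area $L$ which is the disjoint union of nonempty minimal surfaces $\Sigma_0$ and $\Sigma_1$, with $\Sigma_0$ stable. Let $F_k\to E$ be sets with $P(F_k)<L$ such that
\begin{itemize}
\item[(a)] $P(F_k;\S^3\setminus U)\to0$ for every open neighborhood $U$ of $\Sigma$;
\item[(b)] $\limsup_k P(F_k;V)<L$ for some open neighborhood $V$ of $\Sigma_1$.
\end{itemize}
Then $E$ is a union of components of $\S^3\setminus\Sigma$, and $\tau(F_k)=\bar\tau(E)$ for large $k$.
\end{lemma}

\begin{proof}
By (a), $E$ has no perimeter in $\S^3\setminus\Sigma$, which gives the first assertion. Write $E=E^0\sd E^1$ with $\partial E^i\subset\Sigma_i$. Then $P(E^i)<L$ and $\bar\tau(E)=\tau(E^0)+\tau(E^1)$.

\emph{Step 1: a retraction onto $\Sigma_0$.}
Since $\Sigma_0$ is stable and nondegenerate, there is $\varphi>0$ on $\Sigma_0$ with $J\varphi>0$. Define a function $s$ near $\Sigma_0$ by $\exp_x(s\varphi N)\mapsto s$. The flow of $\nabla s/|\nabla s|^2$ gives coordinates $(x,s)\in\Sigma_0\times[-4r,4r]$ on a neighborhood of $\Sigma_0$ disjoint from $\Sigma_1$, in which
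\[
g=u^2ds^2+g_s,\qquad u(\cdot,0)=\varphi.
\]
The mean curvature of the level sets of $s$ vanishes at $s=0$, and its derivative there is $J\varphi>0$. So, if $r$ is small, the area element of $g_s$ is nondecreasing in $|s|$ on each side of $\Sigma_0$.

For $t\in[0,1]$, let $q_t(x,s)=(x,ts)$. A $2$-vector at $(x,s)$ is an orthogonal sum $\xi+\partial_s\wedge v$, with $\xi$ and $v$ tangent to $\Sigma_0$. Its image under $q_t$ is the orthogonal sum $\xi+t\,\partial_s\wedge v$ at $(x,ts)$. The norm of the first term does not increase. The norm of the second is multiplied by at most $te^{Cr(1-t)}$, which is at most $1$ if $r$ is small. Thus $q_t$ does not increase area. We write $U_\rho=\{|s|<\rho\}$.

\emph{Step 2: separating the two parts of $\partial F_k$.}
Let $A=\{r<|s|<3r\}$ and $A'=\{3r/2<|s|<5r/2\}$. The sets $G\in K(P(F_k))$ which agree with $F_k$ outside $A$ and satisfy $\tau(G)=\tau(F_k)$ form a compact family. Let $G_k$ minimize the perimeter in this family. As $\tau$ is locally constant on $K(P(F_k))$, the set $G_k$ minimizes the perimeter in all sufficiently small balls of $A$. Its boundary is therefore minimal in $A$. Moreover,
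\[
P(G_k;\overline A)\le P(F_k;\overline A)\to0.
\]
By the monotonicity formula, $G_k$ has no perimeter in $A'$ for large $k$.

Any limit of the $G_k$ is a union of components of $\S^3\setminus\Sigma$ which agrees with $E$ outside $A$. Hence $G_k\to E$. The set $D_k=G_k\sd E$ has volume tending to zero and no perimeter in $A'$, so it is disjoint from $A'$ for large $k$. Put
\[
G_k^0=E^0\sd(D_k\cap U_{2r}),\qquad G_k^1=E^1\sd(D_k\setminus U_{2r}).
\]
Then $G_k=G_k^0\sd G_k^1$, and
\[
P(G_k^0)=P(G_k;U_{2r}),\qquad P(G_k^1)=P(G_k;\S^3\setminus U_{2r}).
\]
The sum of these perimeters is $P(G_k)<L$, and \eqref{additive} gives
\[
\tau(F_k)=\tau(G_k)=\tau(G_k^0)+\tau(G_k^1).
\]

\emph{Step 3: the value of $\tau$ on each part.}
By (a), $P(G_k^1)\le P(F_k;V)+o(1)$. By (b), the sets $G_k^1$ eventually lie in $K(a)$ for a fixed $a<L$. They converge to $E^1$, so $\tau(G_k^1)=\tau(E^1)$ for large $k$.

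The sets $E^0\sd q_t(D_k\cap U_{2r})$, $t\in[0,1]$, form an $L^1$-continuous path from $E^0$ to $G_k^0$. For $t>0$, the map $q_t$ preserves each side of $\Sigma_0$, so the boundary of this set is $q_t(\partial G_k^0)$. By Step 1, the path lies in $K(P(G_k^0))$. Hence $\tau(G_k^0)=\tau(E^0)$.
\end{proof}

\subsection{The min-max theorem}

Call a smooth metric \emph{generic} if it is bumpy and distinct minimal surfaces have distinct areas. Generic metrics are dense, by \cite[Proposition 3.3]{MMN}.

\begin{proposition}\label{generic}
If $g$ is generic, then one of the alternatives of Theorem \ref{theorem2} holds.
\end{proposition}

\begin{proof}
Suppose that neither holds for $L=\Theta(g)$, and let $\tau$ and $\bar\tau$ be as above. We shall construct a character of order greater than $L$.

Let $\mathcal A$ consist of $0$ and the areas of the minimal surfaces of index at most one. By Lemma \ref{finite}, we can choose $b>L$ so that no sum of two elements of $\mathcal A$ lies in $(L,b]$. A local minimizer $S\in K(b)$ then has $P(S)\le L$. Every component of $\partial S$ has area less than $L$, because the first alternative fails. So $\bar\tau(S)$ is defined.

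\emph{Step 1: if two local minimizers $S\ne S'$ lie in the same component of $K(b)$, then $\bar\tau(S)=\bar\tau(S')$.}

Let $\ell=\ell_g(S,S')$. By \eqref{component} and the first assertion of Lemma \ref{sublevel},
\[
\max\{P(S),P(S')\}<\ell\le b.
\]
Theorem \ref{minmax} gives $\ell\in\mathcal A$, so $\ell\le L$. In particular, $P(S),P(S')<L$, and we have to show that $\tau(S)=\tau(S')$. If $\ell<L$, this follows from \eqref{component}.

Assume that $\ell=L$, and let $\Sigma$ be the unique minimal surface of area $L$. It has index at most one, and it is disconnected because the first alternative fails. Let $\Sigma_0$ be a stable component, and put $\Sigma_1=\Sigma\setminus\Sigma_0$ and $m=|\Sigma_0|$. Choose smooth functions $\zeta,\chi\ge0$ such that the zero set of $\zeta$ is $\Sigma$, $\chi=0$ near $\Sigma_0$, and $\chi=1$ near $\Sigma_1$. For small $\alpha,\kappa>0$, consider the metric $g'=(1+\alpha\zeta+\kappa\chi)g$, for which
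\[
P_{g'}(F)=P(F)+\alpha\int_{\partial F}\zeta+\kappa\int_{\partial F}\chi.
\]
The conformal factor has zero gradient along $\Sigma$, so $\Sigma$ is $g'$-minimal. The number $\ell_{g'}(S,S')$ is close to $L$, and the surfaces $\Sigma^i$ of Lemma \ref{finite} have distinct $g$-areas. Therefore Theorem \ref{minmax} gives, for all sufficiently small $\alpha$ and $\kappa$,
\[
\ell_{g'}(S,S')=|\Sigma|_{g'}=L+\kappa(L-m).
\]
Fix $\alpha$. For each small $\kappa$, choose an $\mathbf F$-continuous path $(F_t)_{t\in[0,1]}$ from $S$ to $S'$ with $P_{g'}(F_t)\le L+\kappa(L-2m/3)$. The interval $[0,1]$ is covered by the relatively open sets
\[
I=\{t:P(F_t)<L\},\qquad I'=\{t:P(F_t)>L-\kappa m/3\}.
\]
For $t\in I'$, the set $F=F_t$ satisfies
\begin{equation}\label{concentration}
P(F)\le(1+\kappa)L,\qquad\int_{\partial F}\zeta\le\frac{\kappa L}{\alpha},\qquad\int_{\partial F}\chi\le L-\frac m3.
\end{equation}

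Let $\mathcal E$ be the finite family of unions of components of $\S^3\setminus\Sigma$, and let $3\eta$ be the least distance between two of its elements. We claim that, if $\kappa$ is small, every set $F$ satisfying \eqref{concentration} is within distance $\eta$ of some $E(F)\in\mathcal E$, and that $\tau(F)=\bar\tau(E(F))$ if moreover $P(F)<L$. Indeed, take sets $F_k$ satisfying \eqref{concentration} with $\kappa_k\to0$. They satisfy conditions (a) and (b) of Lemma \ref{splitting}, and a subsequence converges to an element of $\mathcal E$. By that lemma, they cannot all be counterexamples to the claim.

Fix such a $\kappa$. The function $t\mapsto\tau(F_t)$ is locally constant on $I$, the function $t\mapsto\bar\tau(E(F_t))$ is locally constant on $I'$, and they agree on $I\cap I'$. Together they define a constant function on $[0,1]$. As $0,1\in I$, we get $\tau(S)=\tau(S')$.

\emph{Step 2: the extension.}

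For $E\in K(b)$, set $\hat\tau(E)=\bar\tau(S)$, where $S$ is any local minimizer in the component of $E$ in $K(b)$. By Step 1 and Lemma \ref{sublevel}, $\hat\tau$ is well defined and continuous. It satisfies $\hat\tau(E^c)=\hat\tau(E)+1$. If $P(E)<L$, we may take $S$ in the component of $E$ in $K(P(E))$, and we find $\hat\tau(E)=\tau(E)$. In particular, $\hat\tau(\S^3)=1$.

\emph{Step 3: additivity.}

Let $P(E)+P(F)\le b$. The operation $\sd$ maps the product of a component of $K(P(E))$ and a component of $K(P(F))$ to a connected subset of $K(b)$. To prove that $\hat\tau(E\sd F)=\hat\tau(E)+\hat\tau(F)$, we may thus assume that $E$ and $F$ are local minimizers. Then $P(E)+P(F)\le L$, by the choice of $b$. The identity follows from Step 2 if this inequality is strict, or if $\partial E$ or $\partial F$ is empty.

In the remaining case, write $E=S_1\sd\cdots\sd S_j$ and $F=S_{j+1}\sd\cdots\sd S_k$, where the $\partial S_i$ are the components of $\partial E$ and of $\partial F$. Their areas $a_i$ add up to $L$. Since the second alternative fails, $k\ge3$. With $T=S_1\sd\cdots\sd S_k$, we must show that
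\begin{equation}\label{goal}
\hat\tau(T)=\tau(S_1)+\dots+\tau(S_k).
\end{equation}

Suppose first that for some pair of indices, say $1$ and $2$, the component of $S_1\sd S_2$ in $K(a_1+a_2)$ contains a set $G$ with $P(G)<a_1+a_2$. Since $a_1+a_2<L$, we have $\tau(G)=\tau(S_1)+\tau(S_2)$. The sets $T$ and $G\sd S_3\sd\cdots\sd S_k$ lie in the same component of $K(L)$, and $P(G)+a_3+\dots+a_k<L$. So \eqref{goal} follows from the additivity of $\tau$.

Otherwise, for all $i\ne l$, the component of $S_i\sd S_l$ in $K(a_i+a_l)$ contains a local minimizer of perimeter exactly $a_i+a_l$. By Lemma \ref{sublevel}, this local minimizer is $S_i\sd S_l$ itself. Its boundary is a smooth embedded surface of area $a_i+a_l$ contained in $\partial S_i\cup\partial S_l$. Hence $\partial S_i$ and $\partial S_l$ are two distinct components of it, and they are disjoint. It follows that $\partial T$ is a disconnected stable minimal surface of area $L$, and that the right-hand side of \eqref{goal} is $\bar\tau(T)$.

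If $T$ is a local minimizer, then \eqref{goal} holds by the definition of $\hat\tau$. If not, choose $F_n\to T$ with $P(F_n)<L$. By Lemma \ref{interpolation}, $\hat\tau(T)=\tau(F_n)$ for large $n$. By lower semicontinuity $P(F_n)\to P(T)$, so the perimeter measures of the $F_n$ converge weakly to that of $T$. Lemma \ref{splitting} applies with $\Sigma=\partial T$ and $\Sigma_1=\partial S_1$, and gives $\tau(F_n)=\bar\tau(T)$ for large $n$. This proves \eqref{goal}.

Thus $\hat\tau$ is a character of order $b>\Theta(g)$, which is a contradiction.
\end{proof}

Theorem \ref{theorem2} follows from Lemma \ref{cheeger} and the case $g'=g$ of the next statement.

\begin{theorem}\label{local}
Let $g\in\Gamma$ be bumpy. There are a neighborhood $\mathcal U$ of $g$ and finitely many $C^1$ functions $A_j:\mathcal U\to\mathbb R$ such that, for every $g'\in\mathcal U$, we have $\Theta(g')=A_j(g')$ for some $j$. Each $A_j$ has one of the forms
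\[
A_j(g')=|\Sigma(g')|_{g'}\qquad\text{or}\qquad A_j(g')=|\Sigma'(g')|_{g'}+|\Sigma''(g')|_{g'},
\]
where $\Sigma,\Sigma',\Sigma''$ are connected $g$-minimal surfaces, $\Sigma$ has index at most one, and $\Sigma',\Sigma''$ are stable.
\end{theorem}

\begin{proof}
Apply Lemma \ref{finite} with $\Lambda=\Theta(g)+1$, and shrink $\mathcal U$ so that $\Theta<\Lambda$ on it. Let the $A_j$ be all the functions of the above forms built from the surfaces $\Sigma^i$. By Proposition \ref{generic}, the continuous function $\prod_j(\Theta-A_j)$ vanishes at every generic metric of $\mathcal U$. By density, it vanishes on $\mathcal U$.
\end{proof}

\section{Conformal characterization of the round three-sphere}\label{round}

In this section, we prove a sharp bound for the additive width, of which Theorem \ref{theorem1} is a special case.

\subsection{The additive width along the Yamabe flow}

Let $g\in[g_0]$ be smooth, with $\Vol(g)=2\pi^2$. The normalized Yamabe flow starting at $g$ is
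\[
\partial_tg(t)=(r(t)-R_{g(t)})\,g(t),\qquad g(0)=g,
\]
where $r(t)$ is the mean value of $R_{g(t)}$. It preserves the volume and the conformal class. By a theorem of Ye \cite{Ye}, it exists for all $t\ge0$ and converges smoothly to a metric as $t\to\infty$. The sharp Sobolev inequality on the sphere (see \cite[Section 3]{LP}) states that
\begin{equation}\label{sobolev}
r(t)\ge6,
\end{equation}
with equality if and only if $g(t)$ has constant sectional curvature.

\begin{proposition}\label{derivative}
The locally Lipschitz function $\theta(t)=\Theta(g(t))$ satisfies
\[
\theta'(t)\ge r(t)\,\theta(t)-24\pi\qquad\text{for almost every }t\ge0.
\]
\end{proposition}

\begin{proof}
We use a transversality argument of Marques, Neves and Song \cite[proof of Lemma 2]{MNS}. By White's structure theorem and the theorems of Smale and Sard, every smooth embedding of a compact interval into $\Gamma$ has arbitrarily small smooth perturbations which are bumpy at almost every time. Fix $0\le t_1<t_2$. For $\delta>0$, the path $e^{\delta t}g(t)$ is an embedding, because its volume has positive derivative. So, given $\varepsilon>0$, there is a smooth path $\tilde g:[t_1,t_2]\to\Gamma$, bumpy at almost every time, with
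\[
\|\tilde g(t)-g(t)\|_{C^5}+\|\partial_t\tilde g(t)-\partial_tg(t)\|_{C^5}\le\varepsilon.
\]
Let $\Lambda=1+\max_{[t_1,t_2]}\theta$ and $\tilde\theta(t)=\Theta(\tilde g(t))$. If $\varepsilon$ is small, then $\tilde\theta<\Lambda$, and by compactness Proposition \ref{scalar}(ii) applies to every $\tilde g(t)$ with this $\Lambda$.

Let $t$ be a time at which $\tilde g(t)$ is bumpy and the Lipschitz function $\tilde\theta$ is differentiable. By Theorem \ref{local}, there is a single $A_j$ such that $\tilde\theta=A_j\circ\tilde g$ along a sequence of times converging to $t$ and different from it. The two functions then have the same value and the same derivative at $t$. For each minimal surface $\Sigma$ occurring in $A_j$, the first variation formula gives
\[
\frac{d}{dt}|\Sigma(\tilde g(t))|_{\tilde g(t)}=\frac12\int_\Sigma\tr_\Sigma\partial_t\tilde g(t)
\ge r(t)|\Sigma|-\int_\Sigma R_{\tilde g(t)}-C\varepsilon|\Sigma|,
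\]
where $C$ depends only on the flow on $[t_1,t_2]$. By Proposition \ref{scalar}, the integrals of the scalar curvature add up to at most $24\pi$ if there is one surface, and to at most $16\pi$ if there are two. Hence $\tilde\theta'\ge r\tilde\theta-24\pi-C\Lambda\varepsilon$ almost everywhere. Integrating and letting $\varepsilon\to0$, we obtain
\[
\theta(t_2)-\theta(t_1)\ge\int_{t_1}^{t_2}\big(r(t)\theta(t)-24\pi\big)\,dt.
\]
As $t_1$ and $t_2$ are arbitrary, the proposition follows.
\end{proof}

\subsection{The sharp inequality}

\begin{theorem}\label{theoremW}
Let $g$ be a smooth metric on $\S^3$ conformal to the round metric, and let $\mu$ be an absolutely continuous probability measure. Then
\[
\frac12\,h(g,\mu)\le\Theta(g)\le\Big(\frac{16}{\pi}\Big)^{1/3}\Vol(g)^{2/3}.
\]
The second inequality is an equality if and only if $g$ has constant sectional curvature.
\end{theorem}

\begin{proof}
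The first inequality is Lemma \ref{cheeger}. For the second, we rescale so that $\Vol(g)=2\pi^2$, and the right-hand side becomes $4\pi$. By Proposition \ref{derivative},
\[
\frac{d}{dt}\Big(e^{-6t}\big(\theta(t)-4\pi\big)\Big)\ge e^{-6t}\big(r(t)-6\big)\theta(t)
\]
almost everywhere. The flow converges, so $\theta$ is bounded, by \eqref{lipschitz}. Integrating over $[0,\infty)$, we find
\[
\Theta(g)\le4\pi-\int_0^\infty e^{-6t}\big(r(t)-6\big)\theta(t)\,dt.
\]
By \eqref{sobolev}, $\Theta(g)\le4\pi$. Since $\theta>0$ and $r$ is continuous, equality forces $r(0)=6$, and then $g$ has constant sectional curvature.

Conversely, the isoperimetric inequality on the round sphere shows that $h(g_0)$ is attained by a hemisphere, so $h(g_0)=4/\pi$. By Lemma \ref{cheeger}, $\Theta(g_0)\ge\frac12h(g_0)\Vol(g_0)=4\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
Let $\mu$ be the normalized volume of $g$. Theorem \ref{theoremW} gives
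\[
h(g)\Vol(g)\le2\Big(\frac{16}{\pi}\Big)^{1/3}\Vol(g)^{2/3},
\]
with strict inequality unless $g$ has constant sectional curvature. In that case,
\[
h(g)\Vol(g)^{1/3}=\frac4\pi\,(2\pi^2)^{1/3}=\Big(\frac{128}{\pi}\Big)^{1/3}.\qedhere
\]
\end{proof}

\section{Examples}\label{exa}

We end with two families of examples. They are not used in the proofs above.

\subsection{Berger spheres}

Theorem \ref{theorem1} fails outside the round conformal class, even for metrics arbitrarily close to $g_0$. Let $\omega$ be the $1$-form dual to the unit Hopf vector field, and let
\[
g_\alpha=g_0+(\alpha-1)\,\omega\otimes\omega,
\]
with $\alpha<1$ close to $1$. Then $\Vol(g_\alpha)=2\pi^2\sqrt\alpha$. The Ricci curvature is positive, so the isoperimetric profile is concave \cite{BP}, and $h(g_\alpha)$ is attained by an isoperimetric region of half the volume.

Torralbo and Urbano \cite{TU} proved that such a region is bounded by one of the rotational spheres of constant mean curvature $H$. As $\alpha\to1$, these boundaries converge to a great sphere, so $H\to0$. The enclosed volume depends smoothly on $(\alpha,H)$, and its derivative in $H$ does not vanish at $(1,0)$. The sphere with $H=0$ is a great sphere and bisects the volume. Hence it is the minimizer when $\alpha$ is close to $1$. By the weighted arithmetic-geometric mean inequality and Jensen's inequality, its area is
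\[
4\pi\int_0^1\sqrt{z^2+\alpha(1-z^2)}\,dz>4\pi\int_0^1\alpha^{(1-z^2)/2}\,dz\ge4\pi\alpha^{1/3}.
\]
Therefore
\[
h(g_\alpha)\Vol(g_\alpha)^{1/3}>\frac{8\pi\alpha^{1/3}}{(2\pi^2\sqrt\alpha)^{2/3}}=\Big(\frac{128}{\pi}\Big)^{1/3}.
\]

\subsection{Spheres of positive scalar curvature}

Let $g$ be any metric on $\S^3$ with $R\ge6$. Applying Theorem \ref{theorem2} and Proposition \ref{scalar}(i) to bumpy metrics converging to $g$, we get
\[
\frac12\,h(g)\Vol(g)\le\Theta(g)\le\frac{16\pi}{3}.
\]
On the other hand, Montezuma \cite{Montezuma} constructed metrics on $\S^3$ with $R\ge6$ and arbitrarily large min-max width, by joining many round spheres along a tree. Thus the usual width is not bounded by any multiple of $\Theta$, and the alternatives of Theorem \ref{theorem2} do not hold for it.

\end{document}
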